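\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1.3in]{geometry}

\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ep}{\epsilon}
\newcommand{\emul}{\stackrel{{}_\ast}{\asymp}}
\newcommand{\gmul}{\stackrel{{}_\ast}{\succ}}
\newcommand{\lmul}{\stackrel{{}_\ast}{\prec}}
\DeclareMathOperator{\I}{i}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
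\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Hausdorff dimension of non-uniquely ergodic laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Hausdorff dimension of the set of filling projective measured
laminations, on a surface of genus $g$ with $p$ punctures, that carry exactly
$k$ ergodic measures. For every $1\le k\le 3g-3+p$ it is
$6g-7+2p-\frac12\lfloor k/2\rfloor$. In particular, when $3g-3+p\geq 2$, the
non-uniquely ergodic laminations have codimension exactly $1/2$, and so do the
directions of divergent Teichm\"uller rays. The upper bound follows from
counting geodesics in the thin part of moduli space. The lower bound shows that
$j$ short curves are enough to keep $2j+1$ ergodic measures apart.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,p}$ be an oriented surface of genus $g$ with $p$ punctures, and set
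$\xi=3g-3+p$ and $h=2\xi$. The space $\PML(S)$ of projective measured
laminations is a piecewise linear sphere of dimension $h-1$. It parametrizes the
Teichm\"uller geodesic rays that start at any given point. By Masur
\cite{Masur82} and Veech \cite{Veech}, almost every lamination is filling and
uniquely ergodic. By Masur's criterion \cite{Masur92}, the ray of any other
filling lamination eventually leaves every compact subset of moduli space.

Eskin and Mirzakhani \cite{EM} and Eskin, Mirzakhani and Rafi \cite{EMR} counted
the closed geodesics that stay in the thin part. Closed geodesics have growth
rate $h$, and $j$ short curves lower this rate by at least $j$, up to an
arbitrarily small error. In this paper we study the geodesics that never return
from the thin part, and the laminations that define them. The problem of finding
the Hausdorff dimension of the set of non-uniquely ergodic laminations goes back
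to Masur and Smillie \cite{MS}. We solve it for every surface.

\begin{theorem}\label{Thm:NUE}
If $\xi\ge2$, the set of laminations in $\PML(S)$ that are filling and not
uniquely ergodic has Hausdorff dimension $h-1-\frac12$.
\end{theorem}

The laminations that do not fill form a set of dimension $h-2$, so including
them does not change the answer.

\subsection*{The number of ergodic measures}
We prove a stronger version of Theorem~\ref{Thm:NUE}. Up to scale, a filling
lamination carries at most $\xi$ ergodic transverse measures \cite{Pap}, and
this bound is attained \cite{Gabai}. Let $\cE_k\subset\PML(S)$ be the set of
filling laminations that carry exactly $k$.

\begin{theorem}\label{Thm:main}
For every $1\le k\le\xi$,
\[
\dim_H\cE_k=h-1-\frac12\Big\lfloor\frac k2\Big\rfloor .
\]
The packing dimension of $\cE_k$ is the same.
\end{theorem}

\begin{remark}
The dimension drops only at every second step. On the closed surface of genus
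three, the dimensions of $\cE_1,\dots,\cE_6$ are
$11,\ 10\frac12,\ 10\frac12,\ 10,\ 10,\ 9\frac12$. The reason is that a short
separating curve can keep three ergodic measures apart. There is one on each side
of the curve, and a third in the flat cylinder around it.
\end{remark}

\subsection*{Divergent geodesics}
Fix a point $X$ in the Teichm\"uller space $\cT(S)$. Let $\cD_j(X)\subset\PML(S)$
be the set of laminations whose ray $X_t$ from $X$ has the following property:
for every $\ep>0$ and all large $t$, at least $j$ curves have extremal length at
most $\ep$ on $X_t$. Thus $\cD_1(X)$ is the set of directions that diverge in
moduli space.

\begin{theorem}\label{Thm:div}
For every $X\in\cT(S)$ and $1\le j\le\xi/2$, we have
$\dim_H\cD_j(X)=h-1-\frac j2$.
\end{theorem}

\subsection{Notes on the proof}

\subsection*{1.}
A lamination with $k$ ergodic measures forces $j=\lfloor k/2\rfloor$ curves to be
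short (Proposition~\ref{Prop:short}). A ray stays in this part of moduli space
for time $t$ with probability at most about $e^{-jt}$, and time $t$ corresponds
to the scale $e^{-2t}$ in $\PML(S)$. This gives the upper bound
(\S\ref{Sec:thin}).

\subsection*{2.}
For the lower bound we cut $S$ along $j$ curves into $k-j$ subsurfaces and some
pairs of pants. Each of the $k$ measures is assigned to one curve or to one
subsurface. A long step consists of large Dehn twists about the curves and nearly
arbitrary mapping classes of the subsurfaces. Between two long steps we replace
the $j$ curves by curves that cross them. This mixes the measures, but only by a
triangular matrix. We make the off-diagonal entries negligible by giving the $k$
measures very different lengths (\S\ref{Sec:tree}).

\subsection*{3.}
The main difficulty is that the mapping class group is far from conformal on
$\PML(S)$, so the number of choices does not determine the dimension. We must
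show that the loss of $e^{-jt}$ occurs entirely in the most strongly contracted
directions. We do this by slicing with a fixed family of $k$--planes that are
dual, for the Thurston form, to the $k$ measures (\S\ref{Sec:count}). The slices
determine the limit set only if the remaining directions contract much faster
than the errors accumulate. This is arranged in \S\ref{Sec:contract}.

\subsection{Further remarks and references}

\subsection*{1.}
Masur and Smillie \cite{MS} proved that the codimension in
Theorem~\ref{Thm:NUE} is less than $1$. Masur \cite{Masur92} proved that the
non-ergodic directions on any flat surface have dimension at most $1/2$. Cheung
\cite{Cheung} gave the first surfaces on which this bound is attained; see also
\cite{CHM}. Athreya and Chaika \cite{AC} obtained codimension $1/2$ in the
stratum $\mathcal H(2)$, and Chaika and Masur \cite{CM} obtained it for the
hyperelliptic Rauzy classes of interval exchanges. Through the hyperelliptic
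involution, \cite{AC} gives Theorem~\ref{Thm:NUE} when $\xi=2$. To our knowledge
the theorem was open for $\xi\ge3$, and the dimension of $\cE_k$ was not known
for any $k\ge3$. For directions that diverge only on average, see
\cite{AAEKMU,AM}.

\subsection*{2.}
The use of large twists to produce non-uniquely ergodic laminations goes back to
Keane \cite{Keane}, and appears in \cite{Gabai,LLR,BLMR}. The idea of letting the
dynamics run freely on a subsurface, and of computing the dimension in planes,
is present in \cite{CM}. Proposition~\ref{Prop:short} is a version of Masur's
criterion, and is related to results of Lenzhen and Masur \cite{LM} and of
McMullen \cite{McM}. Lemma~\ref{Lem:ineq} is the inequality used in \cite{EM} and
\cite{EMR}.

\subsection*{3.}
We work in $\PML(S)$, which corresponds to the principal stratum of quadratic
differentials. We make no claim about the other strata, or about the directions
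on a single flat surface.

\subsection{Choosing constants}\label{Sec:constants}
In the lower bound we first fix a small $\delta>0$, which is the loss in
dimension that we allow, and we set $K=\delta^{-2}$. Next we choose $\eta>0$ so
small that Proposition~\ref{Prop:family} applies and $K\eta<1$. Finally we take
the initial scale $\Lambda_0$ large. A constant $C$ that appears in an exponent
depends only on the topology of $S$, and may change from line to line.

\subsection{Notation}
We write $A\lmul B$, or $A=O(B)$, if $A\le cB$ for a constant $c$. We write
$A\emul B$ if $A\lmul B\lmul A$. In \S\ref{Sec:tree} and \S\ref{Sec:count} these
constants may depend on $\delta$ and $\eta$, but not on $\Lambda_0$ or on the
step of the construction.

\section{Measured laminations and Teichm\"uller space}

We recall here the results that we use. General references are \cite{FLP} and
\cite{PH}.

\subsection{Measured laminations}
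A \emph{curve} is an isotopy class of essential, non-peripheral simple closed
curves. Let $\ML(S)$ be the space of compactly supported measured laminations,
$\I(\cdot,\cdot)$ the intersection number and $\vol$ the Thurston measure. Let
$\Mod(S)$ be the pure mapping class group. A lamination $x$ is \emph{filling} if
$\I(x,\gamma)>0$ for every curve $\gamma$. In this case
$\{z\mid\I(x,z)=0\}$ is the cone of transverse measures on the support of $x$,
and its dimension is the number of ergodic measures.

Fix a finite filling set of curves $\Gamma$ such that
$x\mapsto(\I(x,\beta))_{\beta\in\Gamma}$ is injective. Define
\[
|x|=\sum_{\beta\in\Gamma}\I(x,\beta),\qquad \hat x=\frac x{|x|},\qquad
d(x,y)=\sup_{z\neq0}\frac{|\I(x,z)-\I(y,z)|}{|z|}.
\]
The intersection number is Lipschitz in piecewise linear coordinates
\cite{Rees,LS}. Hence $d$ is bi-Lipschitz to the distance in these coordinates,
and also to $\max_{\beta\in\Gamma}|\I(x,\beta)-\I(y,\beta)|$. We write
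$x=y+O(D)$ for $d(x,y)\lmul D$. Laminations with zero intersection number can be
added, and $\I(\cdot,z)$ is additive on such sums. We use the same symbol for a
subset of $\PML(S)$ and for the cone over it. The dimension of the cone is larger
by one.

For $f\in\Mod(S)$ let $\|f\|=\sup_x|fx|/|x|$. Since $|fx|=\I(x,f^{-1}\Gamma)$, we
have
\begin{equation}\label{Eq:norm}
\|f\|\emul\I(f\Gamma,\Gamma)\emul\|f^{-1}\|
\qquad\text{and}\qquad d(fx,fy)\lmul\|f\|\,d(x,y).
\end{equation}
If $T=\prod T_{c_a}^{m_a}$ is a product of Dehn twists about disjoint curves and
the $m_a$ all have the same sign, then \cite[Expos\'e 4]{FLP}
\begin{equation}\label{Eq:twist}
\Big|\I(Tx,z)-\sum_a|m_a|\I(x,c_a)\I(c_a,z)\Big|\le\I(x,z).
\end{equation}
In particular $Tx=\sum|m_a|\I(x,c_a)\,c_a+O(|x|)$.

\subsection{Subsurfaces}

\begin{lemma}\label{Lem:zero}
Let $H$ be a finite sum of functions $\I(\cdot,\beta)$. For every $x$ there is
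$x'$ with $H(x')=0$ and $x=x'+O(H(x))$.
\end{lemma}

\begin{proof}
The space $\ML(S)$ is a finite union of polyhedral cones on which $H$ is linear.
Write $x$ as a non-negative combination of the generators of such a cone, and
delete the generators on which $H$ is positive.
\end{proof}

Let $Z$ be a component of the complement of a multicurve, with $\xi(Z)\ge1$. We
treat its boundary components as punctures, set $h_Z=2\xi(Z)$, and fix a set of
curves $\Gamma_Z$ for $Z$ as above. The inclusion $\ML(Z)\subset\ML(S)$ is
piecewise linear, so it is bi-Lipschitz. For $x\in\ML(S)$ let
$|x|_Z=\I(x,\partial Z)+\I(x,\Gamma_Z)$. Applying Lemma~\ref{Lem:zero} to
$|\cdot|_Z$, we get
\begin{equation}\label{Eq:sub}
\I(x,z)\lmul|x|_Z\,|z|\quad\text{for }z\in\ML(Z),\qquad\text{and}\qquad
d(fx,x)\lmul|x|_Z
\end{equation}
for every fixed mapping class $f$ supported in $Z$.

\subsection{Charts}\label{Sec:charts}
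A \emph{chart} is the cone $P(\tau)\subset\ML(S)$ of laminations carried by a
complete train track $\tau$. It is a convex cone in a vector space of dimension
$h$, on which $\vol$ is a Lebesgue measure. The vector sum of two laminations in
$P(\tau)$ with zero intersection number is their sum as laminations. For every
curve $\gamma$, the function $\I(\cdot,\gamma)$ is convex on $P(\tau)$
\cite[Appendix A]{Mir08}. The Thurston form $\langle\cdot,\cdot\rangle$ is a
non-degenerate bilinear form on the vector space \cite[\S3.2]{PH}. It is an
algebraic count of intersection points, so
\begin{equation}\label{Eq:form}
|\langle x,y\rangle|\lmul\I(x,y)\qquad\text{for }x,y\in P(\tau).
\end{equation}
Every proper compact subset of $\PML(S)$ lies in the interior of some chart.
Indeed, a high power of a suitable pseudo-Anosov map moves it into the interior
of a given chart.

\subsection{Counting mapping classes}
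We regard $\Gamma_Z$ as a geodesic current on $Z$.

\begin{theorem}[Mirzakhani \cite{Mir16}, Erlandsson--Souto \cite{ES}]
\label{Thm:ES}
As $L\to\infty$, the measures
$L^{-h_Z}\sum_{f\in\Mod(Z)}\delta_{f\Gamma_Z/L}$ on the space of geodesic
currents converge weakly to a positive multiple of the Thurston measure on
$\ML(Z)$. In particular, $O(L^{h_Z})$ elements of $\Mod(Z)$ have norm at most
$L$.
\end{theorem}

\subsection{Teichm\"uller space}
Given $X\in\cT(S)$ and $x\in\ML(S)$, there is a unique quadratic differential on
$X$ with vertical measured foliation $x$ \cite{HM}. We rescale it to have area
one. The \emph{ray of $x$} is the geodesic $X_t$ obtained by expanding the
horizontal direction by $e^t$ and contracting the vertical direction by $e^{-t}$.
Along it, $\Ext_{X_t}(x)=e^{-2t}\Ext_X(x)$. For every $Y\in\cT(S)$ we have
\begin{equation}\label{Eq:ext}
\sqrt{\Ext_Y(x)}=\sup_{z\ne0}\frac{\I(x,z)}{\sqrt{\Ext_Y(z)}}
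\qquad\text{and}\qquad\vol\{\Ext_Y\le1\}\lmul1 .
\end{equation}
For the equality see \cite{GM}. The volume bound is uniform in $Y$ by
\cite[Theorem 5.1]{Minsky}: in Dehn--Thurston coordinates for a short pants
decomposition, the set lies in a box with sides $O(\Ext_Y(c)^{\pm1/2})$ for each
pants curve $c$.

As in \cite{EMR}, fix a small $\ep_*>0$ and let
\[
G(Y)=1+\prod_{\Ext_Y(\alpha)\le\ep_*}\Ext_Y(\alpha)^{-1/2}.
\]
This function changes by a bounded factor on balls of bounded radius. The
following is the case $j=0$, for the principal stratum, of
\cite[Proposition 6.3]{EMR}. It is deduced there from \cite[Theorem 5.1]{EMR}.

\begin{theorem}[Eskin--Mirzakhani--Rafi]\label{Thm:EMR}
Let $\xi(Z)\geq1$. There is $c_1$ such that, for every $c_1$--separated set
$\cN\subset\cT(Z)$, every $X\in\cT(Z)$ and every $s\ge1$,
\[
\sum_{Y\in\cN\cap B(X,s)}G(Y)\lmul s^Ce^{h_Zs}\,G(X).
\]
\end{theorem}

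We also use Minsky's product region theorem \cite{Minsky}. Let $\alpha$ be a
multicurve with $j$ components. On the set where these components have extremal
length at most $\ep_*$, Fenchel--Nielsen coordinates give a map to
$(\mathbb H^2)^j\times\cT(S\setminus\alpha)$ that changes distances by a bounded
additive amount. Here the product has the supremum metric, $\mathbb H^2$ has
curvature $-4$, and the height in each factor $\mathbb H^2$ is the reciprocal of
the length of the curve. The extremal lengths of curves disjoint from $\alpha$
change by a bounded factor under this map.

\section{Geodesics in the thin part of moduli space}\label{Sec:thin}

In this section we prove the upper bounds.

\subsection{Ergodic measures and short curves}

\begin{proposition}\label{Prop:short}
Let $x$ be filling. Suppose that its support carries $k\ge2$ linearly independent
transverse measures, each bounded by a multiple of $x$. Then
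$x\in\cD_{\lfloor k/2\rfloor}(X)$ for every $X$.
\end{proposition}

\begin{proof}
The Radon--Nikodym derivatives of the $k$ measures with respect to $x$ give $k$
independent bounded functions on $X$ that are constant along vertical leaves.
Hence there are disjoint sets $A_1,\dots,A_k$ of positive area, each a union of
vertical leaves. Suppose that $t_n\to\infty$ and that $X_{t_n}$ converges to a
stable surface with $j$ nodes. It is enough to prove that $k\le2j+1$. We pass to
subsequences freely.

Let $q_n$ be the quadratic differential on $X_{t_n}$, and view the indicator
function $f$ of one of the sets $A_a$ as a function on $X_{t_n}$. Write $P+s$ for
the point at horizontal distance $s$ from $P$. A horizontal distance $s$ on
$X_{t_n}$ is a distance $e^{-t_n}s$ on $X$, and translations are continuous in
$L^1$. Therefore
\begin{equation}\label{Eq:hopf}
\int_{X_{t_n}}\int_{-1}^1|f(P+s)-f(P)|\,ds\,dP\longrightarrow0 .
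\end{equation}

The stable surface has at most $j+1$ components. On each of them $q_n$ converges,
locally uniformly away from the nodes and punctures, to a differential $q$.
Suppose $q\ne0$. On a small flat rectangle, $f$ depends only on the horizontal
coordinate, so by \eqref{Eq:hopf} it converges in $L^1$ to the constant $0$ or
$1$. The complement of the zeros of $q$ is connected, so the constant is the same
for all rectangles. Thus each component receives area from at most one $A_a$. The
area within coordinate distance $\rho$ of a puncture is $O(\rho)$, since the
poles are at most simple.

Near a node, $X_{t_n}$ contains a plumbing annulus $\{|s_n|<|z|<1\}$ with
$s_n\to0$. On it
\[
q_n=\big(b_n+u_n(z)+v_n(s_n/z)\big)\frac{dz^2}{z^2},
\]
where $|u_n(z)|,|v_n(z)|\lmul|z|$ for $|z|\le1/2$, by the area bound and the
Cauchy estimates. The neck $\cN_\rho=\{|s_n|/\rho<|z|<\rho\}$ has area
$2\pi|b_n|\log(\rho^2/|s_n|)+O(\rho)$. If $b_n\log|s_n|\to0$, this is
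$O(\rho)+o(1)$. Otherwise $|b_n|\emul1/\log(1/|s_n|)$, and we put
$\rho_n=|b_n|^2$. Then $\cN_\rho\setminus\cN_{\rho_n}$ has area $O(\rho)+o(1)$,
and on $\cN_{\rho_n}$ we have $q_n=b_n(1+o(1))\,dz^2/z^2$. Integrating
$\sqrt{q_n}$, we see that all but $o(1)$ of the area of $\cN_{\rho_n}$ lies in a
flat cylinder. Its circumference tends to zero and its height tends to infinity.

This cylinder is not vertical, because $x$ fills. The vertical arcs that cross it
form a circle whose length tends to zero, and $f$ is a function on this circle.
At points farther than $1$ from the boundary, horizontal translation by
$|s|\le1$ acts on the circle as the rotation by $s$. These rotations become
uniformly distributed. So by \eqref{Eq:hopf}, $f$ is close in $L^1$ to a constant
on the cylinder, and the cylinder receives area from at most one $A_a$.

Now let $\rho\to0$. Each $A_a$ has a fixed positive area, so $k\le(j+1)+j$.
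\end{proof}

\subsection{The main inequality}

\begin{lemma}\label{Lem:ineq}
There is $c$ with the following property. Let $\cN\subset\cT(S)$ be
$c$--separated and let $s\ge1$. If $j$ curves have extremal length at most
$\ep_*e^{-2s}$ on $X$, then
\[
\sum_{Y\in\cN\cap B(X,s)}G(Y)\lmul s^Ce^{(h-j)s}\,G(X).
\]
\end{lemma}

\begin{proof}
The ball lies in the product region of the $j$ curves. There $G$ is comparable to
the product of the functions $\sqrt y$ on the factors $\mathbb H^2$, where $y$ is
the height, and of the functions $G$ on the factors $\cT(Z)$. Choose a maximal
$c_1$--separated set in each factor. If $c$ is large, distinct points of $\cN$
are near distinct points of the product of these sets. So the sum is bounded by a
product of sums over balls of radius $s+O(1)$ in the factors.

In $\mathbb H^2$, the average of $\sqrt y$ over the circle of radius $r$ about a
point of height $y_0$ is $O((1+r)e^{-r}\sqrt{y_0})$, and this circle has length
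$O(e^{2r})$. Hence such a factor contributes $O(se^s\sqrt{y_0})$. To the other
factors we apply Theorem~\ref{Thm:EMR}. Since $\sum h_Z=h-2j$, the lemma follows.
\end{proof}

\begin{proposition}\label{Prop:upper}
As subsets of $\ML(S)$, the cones $\cD_j(X)$, and $\cE_k$ for
$\lfloor k/2\rfloor=j\ge1$, have packing dimension at most $h-j/2$.
\end{proposition}

\begin{proof}
For every $x$ in one of these cones there is $\bar x\in\cD_j(X)$ with
$\I(x,\cdot)\le\I(\bar x,\cdot)$. In the first case take $\bar x=x$. In the second
add all the ergodic measures to $x$ and use Proposition~\ref{Prop:short}.

Fix $\delta>0$, a maximal $c$--separated set $\cN$, a large $s$, and then a small
$\ep$. For $N\in\mathbb N$, let $\cS_N$ be the set of those $x$ for which
$\bar x$ can be chosen with $|\bar x|\le N$, and with $j$ curves of extremal
length at most $\ep$ at every time $t\ge N$ along its ray. The sets $\cS_N$ cover
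the two cones. It is enough to bound their upper box dimension. Constants may now
depend on $N$ and $X$.

Approximate the ray of $\bar x$ at the times $N,N+s,\dots,t=N+ns$ by points of
$\cN$. Apply Lemma~\ref{Lem:ineq} $n$ times, with radius $s+2c$. Since $s$ is
large and $G\ge1$, there are $O(e^{(h-j+\delta)t})$ possibilities for the last
point $Y$. For this point, $\Ext_Y(x)\le\Ext_Y(\bar x)\lmul e^{-2t}$. Also
$|z|\lmul e^t\sqrt{\Ext_Y(z)}$ for all $z$, so by \eqref{Eq:ext} the function
$\sqrt{\Ext_Y}$ is $O(e^t)$--Lipschitz. Hence the $e^{-2t}$--neighborhood of
$\cS_N$ is covered by the sets $\{\Ext_Y\lmul e^{-2t}\}$. By \eqref{Eq:ext}, each
of these has volume $O(e^{-ht})$. The neighborhood therefore has volume
$O(e^{-(j-\delta)t})$, and $\cS_N$ has upper box dimension at most
$h-(j-\delta)/2$.
\end{proof}

\section{Contracting mapping classes of a subsurface}\label{Sec:contract}

We need a family of mapping classes of a subsurface that has almost the maximal
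growth rate, and whose members are close to having rank one. The point of the
next statement is that the gain in (4) is an arbitrarily large multiple of the
loss in (1).

\begin{proposition}\label{Prop:family}
Let $c$ be a curve in a subsurface $Z$ and let $K\ge1$. For every sufficiently
small $\eta>0$ there are sets $\cW(L)$, defined for all large $L$, of mapping
classes of $S$ supported in $Z$, with the following properties. The constants do
not depend on $L$.
\begin{enumerate}[\quad(1)]
\item The elements of $\cW(L)$ are distinct in $\Mod(Z)$, and
$|\cW(L)|\gmul L^{h_Z-\eta}$.
\item For $W\in\cW(L)$ and $x\in\ML(S)$, we have $d(W^{-1}x,x)\lmul L|x|_Z$.
\item We have $|Wc|\emul L$. For $z\in\ML(Z)$ and either choice of sign,
\[
\I(z,c)+L^{-1}\I(z,W^{\pm1}c)\gmul|z| .
\]
\item For every $x\in\ML(S)$ there is $t\ge0$ such that
\[
|\I(Wx,\beta)-t\I(Wc,\beta)|\lmul L^{1-K\eta}|x|
\qquad\text{for all }\beta\in\Gamma_Z .
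\]
\end{enumerate}
\end{proposition}

\begin{proof}
In the first three steps we work in $Z$, with the norm defined by
$\Gamma=\Gamma_Z$.

\subsection*{Step 1: Two cones}
Take a quadratic differential on $Z$ in the principal stratum that has no
horizontal or vertical saddle connection. Near it, the real and imaginary parts
of the period coordinates are train track coordinates for the two foliations, and
the area is the cup product. This gives closed convex cones $U$ and $U^*$, each
with non-empty interior in a chart, such that $\I$ is a non-degenerate bilinear
pairing on $U\times U^*$ (see also \cite[\S3.4]{PH}), and
\begin{equation}\label{Eq:fill}
\I(z,\hat u)+\I(z,\hat v)\gmul|z|\qquad
\text{for }z\in\ML(Z),\ u\in U,\ v\in U^*.
\end{equation}
In particular $\I(u,v)\emul|u||v|$. If $fU\subset U$ and $f^{-1}U^*\subset U^*$,
then $f$ is linear on $U$, because $\I(fu,v)=\I(u,f^{-1}v)$.

\subsection*{Step 2: Most mapping classes have almost rank one}
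Let $\ell_f=\I(f\Gamma,\Gamma)=\ell_{f^{-1}}$. Given $\theta'>0$ and $\ell$ large,
we claim that for at least half of the $f\in\Mod(Z)$ with
$\ell/2\le\ell_f\le\ell$ there are unit laminations $\lambda,\lambda'$ such that,
for all $x$,
\begin{equation}\label{Eq:rank1}
d\big(fx,\ \ell_f\I(x,\lambda')\lambda\big)\le\theta'\ell|x|,\qquad
d\big(f^{-1}x,\ \ell_f\I(x,\lambda)\lambda'\big)\le\theta'\ell|x| .
\end{equation}
Let $\cU$ be a compact set of filling, uniquely ergodic unit laminations that has
more than $9/10$ of the total measure. By Theorem~\ref{Thm:ES}, if $\ell$ is
large then for at least half of these $f$ both $f\Gamma/\ell_f$ and
$f^{-1}\Gamma/\ell_f$ lie in a prescribed neighborhood of $\cU$. So it is enough
to prove \eqref{Eq:rank1} for large $n$ along a sequence $f_n$ with
$\ell_{f_n}\to\infty$ and
\[
f_n\Gamma/\ell_{f_n}\to\lambda\in\cU,\qquad
f_n^{-1}\Gamma/\ell_{f_n}\to\lambda'\in\cU .
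\]
We use a standard argument (compare \cite{KM}). Let $x_n\to x$, and let $y$ be a
limit of $f_nx_n/\ell_{f_n}$. Then $|y|=\I(x,\lambda')$ and
$\I(y,\lambda)=\lim\I(x_n,\Gamma)/\ell_{f_n}^2=0$. Hence
$y=\I(x,\lambda')\lambda$. The same argument applies to the inverses, and the
claim follows.

\subsection*{Step 3: Letters}
Fix closed subcones $U_0$ and $U_0^*$, with non-empty interior, of the interiors
of $U$ and $U^*$. The action on $\PML(Z)$ is minimal, so finitely many translates
of each cover $\ML(Z)$. Multiply each $f$ from Step 2 on both sides by elements of
a fixed finite set. We obtain $\gmul\ell^{h_Z}$ elements $\fg$ that satisfy
\eqref{Eq:rank1}, up to constants, with $\lambda\in U_0$ and $\lambda'\in U_0^*$.
Here the constants do not depend on $\theta'$ or $\ell$. If $\theta'$ is small,
then
\[
\fg U\subset U,\qquad\fg^{-1}U^*\subset U^*,\qquad
|\fg u|\emul\ell|u|,\qquad|\fg^{-1}v|\emul\ell|v|
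\]
for $u\in U$ and $v\in U^*$. Moreover $\fg U$ lies in a fixed closed subcone of
the interior of $U$, and has diameter $O(\theta')$ in the Hilbert metric of $U$.

Suppose that $\fg u=\fg'u'$ with $u,u'\in U$ and $|u|\emul|u'|\emul1$. Fix
$y\in U^*$, and put $v=\fg^{-1}y/\ell$ and $v'=\fg'^{-1}y/\ell$. Then
$f=\fg^{-1}\fg'$ sends $(u',v')$ to $(u,v)$. By \eqref{Eq:fill},
\[
|fz|\lmul\I(fz,u)+\I(fz,v)=\I(z,u')+\I(z,v')\lmul|z| .
\]
So $f$ belongs to a fixed finite set. Hence a definite fraction of the elements
$\fg$ have projectively disjoint images $\fg U$. We call these \emph{letters}.
They generate a free semigroup.

We now rescale $\ell$ by a constant and summarize. There is $0<c_0<1$ such that,
for every $\theta>0$ and all large $\ell$, there are at least $c_0\ell^{h_Z}$
letters. Each letter multiplies norms on $U$ by a factor between $2$ and $\ell$,
and has an image of Hilbert diameter at most $\theta$. Take
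\[
\theta=c_0^K\qquad\text{and}\qquad\ell=c_0^{-1/\eta},
\]
which is allowed for all small $\eta$. Then there are at least $\ell^{h_Z-\eta}$
letters. By Birkhoff's theorem \cite{Birkhoff}, the image of $U$ under a word of
length $n$ has Hilbert diameter at most $\theta^n=\ell^{-K\eta n}$. From now on
the constants may depend on the letters.

\subsection*{Step 4: Words}
Choose $f_0,f_1\in\Mod(Z)$ such that $f_0$ maps $c$ and all curves of $\Gamma$
into the interior of $U$, and $f_1^{-1}c\in U^*$. Take any word of length
$\lfloor\log L/\log\ell\rfloor$. Add copies of one fixed letter on the left until
the resulting word $\fg_1\cdots\fg_n$ satisfies
$|\fg_1\cdots\fg_nf_0c|\emul L$. Set
\[
V=f_1\fg_1\cdots\fg_nf_0\qquad\text{and}\qquad W=V^{-1}.
\]
We regard these as mapping classes of $S$, by fixing a lift supported in $Z$ of
$f_0$, $f_1$ and each letter. This defines $\cW(L)$, and (1) holds.

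A word maps $U$ linearly into itself, so it expands any two fixed interior
vectors by comparable amounts. By \eqref{Eq:norm}, the norm in $\Mod(Z)$ of
$V_l=\fg_l\cdots\fg_nf_0$ is therefore comparable to $|V_lc|$. These numbers grow
geometrically as $l$ decreases, and $|V_1c|\emul L$. By \eqref{Eq:sub},
\[
|V_lx|_Z=\I(x,\partial Z)+\I(x,V_l^{-1}\Gamma)\lmul|V_lc|\,|x|_Z ,
\]
and the next factor of $V$ moves $V_lx$ by $O(|V_lx|_Z)$. Summing over $l$ gives
(2).

The pair $(Vc,c)$ lies in $f_1U\times f_1U^*$, and the pair $(c,Wc)$ lies in
$f_0^{-1}U\times f_0^{-1}U^*$. Hence $|Wc|\emul\I(c,Wc)=\I(Vc,c)\emul L$, and (3)
follows from \eqref{Eq:fill}.

Finally, let $D=L^{1-K\eta}$. By the bound on Hilbert diameters,
$V\beta=s_\beta Vc+O(D)$ for some $s_\beta>0$, for each $\beta\in\Gamma$. So
\[
\I(Wx,\beta)=\I(x,V\beta)=s_\beta\I(x,Vc)+O(D|x|).
\]
Comparing with the same formula for $x=c$ gives (4), with
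$t=\I(x,Vc)/\I(c,Vc)\lmul|x|$.
\end{proof}

\section{A tree of laminations}\label{Sec:tree}

For the rest of the paper, fix $2\le k\le\xi$ and $j=\lfloor k/2\rfloor$. The
constants are chosen as in \S\ref{Sec:constants}.

\subsection{The subsurfaces}

\begin{lemma}
There are disjoint curves $c_1,\dots,c_j$ whose complement has exactly $k-j$
components that are not pairs of pants.
\end{lemma}

\begin{proof}
From a surface of complexity at least $3$, one can cut off a one-holed torus or a
four-holed sphere along a single curve. What remains has complexity smaller by
$2$. If $k=2j+1$, do this $j$ times. If $k=2j$, do it $j-1$ times. The remaining
surface then has complexity at least $2$. Cut it along a non-separating curve, or
along a curve that bounds a pair of pants.
\end{proof}

Call these components $Z_{j+1},\dots,Z_k$, so that $\sum h_{Z_a}=h-2j$. Extend
$c_1,\dots,c_j$ to a pants decomposition. For $a>j$ let $c_a$ be one of its curves
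in $Z_a$, and let $\cW_a(L)$ be given by Proposition~\ref{Prop:family} for
$(Z_a,c_a)$. For $a\le j$ let $d_a$ be a curve that crosses $c_a$ and no other
pants curve. Define
\[
\psi=T_{d_1}\cdots T_{d_j}\qquad\text{and}\qquad\phi_a(y)=\I(\psi y,c_a),
\quad1\le a\le k .
\]
We say that a lamination $e$ has \emph{type $b$} if $b\le j$ and $e$ is a multiple
of $c_b$, or if $b>j$ and $e\in\ML(Z_b)$. For $a>j$ the map $\psi$ fixes $c_a$,
so $\phi_a=\I(\cdot,c_a)$. For $b\le j$ we have
$\psi c_b=T_{d_1}\cdots T_{d_b}c_b$. Hence
\begin{equation}\label{Eq:tri}
\phi_a(e)=0\quad\text{if $e$ has type $b<a$},\qquad\text{and}\qquad
\phi_b(c_b)=\I(d_b,c_b)^2>0\quad\text{if }b\le j .
\end{equation}

Let $\cV_a=\{\hat c_a\}$ for $a\le j$. For $a>j$, let $\cV_a$ be the closure of
the set of all $Wc_a/|Wc_a|$ with $W\in\bigcup_L\cW_a(L)$. By
Proposition~\ref{Prop:family}(3), we have $\phi_a\emul1$ on $\cV_a$. There is
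$\ep_0>0$ such that
\begin{equation}\label{Eq:coercive}
\sum_a\phi_a(y)+\sum_a\I(y,v_a)\ge2\ep_0|y|\qquad
\text{for all }y\in\ML(S),\ v_a\in\cV_a .
\end{equation}
By compactness, it is enough to check that the left side vanishes only at $y=0$.
If it vanishes, then $y$ does not cross $c_1,\dots,c_j$, so it is a sum of
laminations of the $k$ types. Those of type $a>j$ vanish by
Proposition~\ref{Prop:family}(3). The others then vanish by \eqref{Eq:tri}.

We define a closed cone with non-empty interior by
\[
\cY=\Big\{y\in\ML(S)\ \Big|\ \sum_a\phi_a(y)\ge\ep_0|y|\Big\}.
\]

\subsection{The tree}
Set
\[
\Lambda_n=\Lambda_0^{(1+\delta)^n},\qquad R_n=\Lambda_n^\eta,\qquad
Q_0=1,\qquad Q_n=\Lambda_1\cdots\Lambda_n .
\]
Then $\Lambda_{n+1}=\Lambda_1Q_n^\delta$ and $R_1\cdots R_n=Q_n^\eta$. Also
$\sum_{l\ge n}R_l^{-1}\lmul R_n^{-1}$, since $\Lambda_0$ is large. One should
think of $\Lambda_n$ as the size of the $n$th step, and of powers of $R_n$ as
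errors.

We build a rooted tree. Each node $w$ carries a mapping class $F_w$ and disjoint
weighted curves $\gamma_1(w),\dots,\gamma_k(w)$. The root has level $0$ and
carries
\[
F_w=T_{c_1}^{m_1}\cdots T_{c_k}^{m_k}\psi,\qquad\gamma_a(w)=m_ac_a,\qquad
\text{where }m_a=\lceil R_0^a\rceil .
\]
Let $w$ be a node of level $n$. Write $\Lambda=\Lambda_{n+1}$ and $R=R_{n+1}$, and
put
\[
m=\lceil R^{2k+1}\rceil,\qquad L_a=\frac{Q_{n+1}R^a}{m\,|\gamma_a(w)|}.
\]
A child $w'$ of $w$ is a choice of an integer $m_a\in[mL_a,2mL_a]$ for each
$a\le j$, and of an element $W_a\in\cW_a(L_a)$ for each $a>j$. For $a>j$ we set
$m_a=m$. With $W=W_{j+1}\cdots W_k$, define
\[
N=W\,T_{c_1}^{m_1}\cdots T_{c_k}^{m_k}\,\psi,\qquad e_a=m_aWc_a,\qquad
F_{w'}=F_wN,\qquad\gamma_a(w')=F_we_a .
\]
Note that $e_a$ has type $a$, that $\hat e_a\in\cV_a$, and that
$\phi_a(e_a)\emul|e_a|\emul mL_a$.

\begin{lemma}\label{Lem:tree}
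If $\Lambda_0$ is large, the following hold for every node $w$ of level $n$ and
every child $w'$ of $w$.
\begin{enumerate}[\quad(a)]
\item We have $|\gamma_a(w)|\emul Q_nR_n^a$ and
\[
F_wy=\sum_a\phi_a(y)\gamma_a(w)+O(Q_n|y|).
\]
In particular $\|F_w\|\lmul Q_nR_n^k$, and $|F_wy|\gmul Q_nR_n|y|$ for $y\in\cY$.
\item We have
$Ny=\sum_a\phi_a(y)e_a+O\big(R^{-k-1}|y|\min_a|e_a|\big)$.
\item We have $\hat\gamma_a(w')=\hat\gamma_a(w)+O(1/R_n)$.
\item We have $e_a\in\cY$ and $N(\cY)\subset\cY$.
\item The node $w$ has at least $\Lambda^{h-j}R^{-C}$ children.
\end{enumerate}
\end{lemma}

\begin{proof}
At the root, (a) follows from \eqref{Eq:twist}. Assume (a) for $w$. Then
$L_a\emul\Lambda(R/R_n)^a/m$, so
\begin{equation}\label{Eq:L}
\Lambda R^{-2k-1}\lmul L_a\lmul\Lambda R^{-k-1}\qquad\text{and}\qquad
\max_aL_a\lmul R^k\min_aL_a .
\end{equation}
In particular $L_a$ is large, and (e) follows from
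Proposition~\ref{Prop:family}(1).

Each $W_a$ preserves $|\cdot|_{Z_b}$ for $b\neq a$. So
Proposition~\ref{Prop:family}(2) and \eqref{Eq:norm} give
$\|W\|\lmul\max L_a$. By \eqref{Eq:twist},
\begin{equation}\label{Eq:N}
Ny=\sum_a\phi_a(y)e_a+O\big(|y|\max_aL_a\big).
\end{equation}
This gives (b). By \eqref{Eq:coercive}, every non-negative combination $y$ of the
$e_a$ satisfies $\sum\phi_a(y)\ge2\ep_0|y|$. Together with (b), this gives (d).

If $e$ has type $b$, then (a) and \eqref{Eq:tri} give
\begin{equation}\label{Eq:type}
F_we=\phi_b(e)\gamma_b(w)+O\big(|e|\,|\gamma_b(w)|/R_n\big).
\end{equation}
Taking $e=e_b$, we obtain (c) and
$|\gamma_b(w')|\emul mL_b|\gamma_b(w)|=Q_{n+1}R^b$. Applying $F_w$ to
\eqref{Eq:N}, we obtain the formula for $F_{w'}y$ with an error
\[
O\big(Q_nR_n^k\cdot\Lambda R^{-k-1}|y|\big)=O(Q_{n+1}|y|/R).
\]
The constants assumed at level $n$ enter these two conclusions only through terms
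that carry a factor $1/R_n$ or $1/R$. So, for $\Lambda_0$ large, (a) holds for
$w'$ with the same constants.
\end{proof}

The next lemma says that the cones $F_w(\cY)$ are very close to being
$k$--dimensional.

\begin{lemma}\label{Lem:flat}
Let $w'$ have level $n+1$. Every $z\in F_{w'}(\cY)$ is within
$R_{n+1}^{-K/2}|z|$ of a non-negative combination of the $\gamma_a(w')$.
\end{lemma}

\begin{proof}
Write $z=F_wNy$ with $y\in\cY$, where $w$ is the parent of $w'$. Let
$u=\prod_{a>j}T_{c_a}^m\,\psi y$, so that $|u|\lmul m|y|$. For
$\beta\in\Gamma_{Z_a}$ we have $\I(Ny,\beta)=\I(W_au,\beta)$. By
Proposition~\ref{Prop:family}(4) and \eqref{Eq:L}, there is $t_a\ge0$ such that
these numbers are within $O(D)$ of $t_a\I(Wc_a,\beta)$, where
\[
D=\Lambda^{1-K\eta}m|y|=\Lambda R^{-K}m|y| .
\]
For $a\le j$ we have $\I(Ny,c_a)=\phi_a(y)\lmul|y|\le D$. By
Lemma~\ref{Lem:zero}, $Ny$ is within $O(D)$ of a sum of laminations of the $k$
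types. For $a>j$, the summand of type $a$ is $t_aWc_a+O(D)$, because
$\Gamma_{Z_a}$ gives bi-Lipschitz coordinates on $\ML(Z_a)$. So $Ny$ is within
$O(D)$ of a non-negative combination of the $e_a$.

Now apply $F_w$. The error becomes $O(Q_{n+1}R^{3k+1-K}|y|)$, while
$|z|\gmul Q_{n+1}R|y|$. Since $K$ is large, the lemma follows.
\end{proof}

\subsection{The limit laminations}
Let $\omega$ be an infinite branch of the tree. By Lemma~\ref{Lem:tree}(c), the
$\hat\gamma_a(w)$ converge along $\omega$ to unit laminations
$\nu_a=\nu_a(\omega)$, and $\nu_a=\hat c_a+O(1/R_0)$. By continuity,
$\I(\nu_a,\nu_b)=0$. By Lemma~\ref{Lem:tree}(d), the cones $F_w(\cY)$ are nested
along $\omega$, and they all contain $\nu_a$. Define
\[
\Delta_\omega=\Big\{\sum_as_a\nu_a\ \Big|\ s\in[1,2]^k\Big\}
\qquad\text{and}\qquad
\Delta=\Big\{\sum_as_a\hat c_a\ \Big|\ s\in[1,2]^k\Big\}.
\]

Fix a chart $P(\tau)$ whose interior contains every non-zero, non-negative
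combination of the $c_a$ (\S\ref{Sec:charts}). By Lemma~\ref{Lem:tree}(a) and
(c), it contains all the cones $F_w(\cY)$ if $\Lambda_0$ is large. From now on we
use its linear structure and a Euclidean distance. The vectors $\hat c_a$ are
linearly independent, since different combinations are different multicurves.
Hence the $\hat\gamma_a(w)$, and likewise the $\nu_a$, are uniformly independent.
Let $\cB\subset P(\tau)$ be a small closed neighborhood of $\Delta$, chosen
independently of $\Lambda_0$.

The function $z\mapsto|F_v^{-1}z|=\I(z,F_v\Gamma)$ is convex on $P(\tau)$. So
Lemma~\ref{Lem:tree}(a) and (d) give a constant $C_1$ with the following
property. If $z$ is a sum of vectors in $F_w(\cY)$ whose norms add up to at most
$4k$, then
\begin{equation}\label{Eq:cell}
|F_v^{-1}z|\le\frac{C_1}{Q_lR_l}
\end{equation}
for every node $v$ on the path from the root to $w$, where $l$ is the level of
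$v$. The \emph{cell} $\cC_w$ is the set of $z\in\cB$ that satisfy
\eqref{Eq:cell} for all these $v$, including $v=w$. The cells are nested, and
$\Delta_\omega\subset\cC_w$ for every $w$ on $\omega$.

\begin{lemma}\label{Lem:mass}
Let $w$ have level $n$, and let $z\in\cB$ satisfy $|F_w^{-1}z|\le2C_1/(Q_nR_n)$.
Then $y=Q_nF_w^{-1}z$ satisfies $|y|\lmul1$ and $\phi_a(y)\gmul R_n^{-k}$ for
every $a$.
\end{lemma}

\begin{proof}
We have $|y|\lmul1/R_n$. By Lemma~\ref{Lem:tree}(a),
$z=\sum t_a\hat\gamma_a(w)+O(1/R_n)$, where $t_a\emul\phi_a(y)R_n^a$. Since $z$ is
close to $\Delta$, every $t_a$ is at least $1/2$.
\end{proof}

\begin{proposition}\label{Prop:exact}
Every $x\in\Delta_\omega$ is filling and has exactly $k$ ergodic measures.
\end{proposition}

\begin{proof}
Let $z\ne0$ satisfy $\I(z,x)=0$. Let $w$ and its child $w'$ lie on $\omega$, with
$w$ of level $n$. Put $y=F_w^{-1}z$ and $y'=Q_{n+1}F_{w'}^{-1}x$, so that
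$\I(y,Ny')=0$. By Lemma~\ref{Lem:tree}(b),
\[
\phi_a(y')\I(y,e_a)\lmul R^{-k-1}|e_a|\,|y'|\,|y| .
\]
Lemma~\ref{Lem:mass} then gives $\I(y,\hat e_a)\lmul|y|/R$ for every $a$. By
\eqref{Eq:coercive}, $y\in\cY$.

Thus $z\in F_w(\cY)$ for every $w$ on $\omega$. By Lemma~\ref{Lem:tree}(a),
$|F_w^{-1}z|\to0$. So $z$ is not a curve, and $x$ is filling. By
Lemma~\ref{Lem:flat}, $z$ is a non-negative combination of the $\nu_a$. The cone
$\{z\mid\I(x,z)=0\}$ is therefore spanned by the $k$ independent measures
$\nu_a$.
\end{proof}

\section{Main counting statement}\label{Sec:count}

Choose a branch $\omega$ at random, by passing from each node to one of its
children with equal probability. Choose $s\in[1,2]^k$ uniformly and
independently. Let $\mu$ be the law of $\sum s_a\nu_a(\omega)$. The goal of this
section is the following estimate.

\begin{theorem}\label{Thm:frostman}
For all $x$ and all small $r$, we have $\mu(B(x,r))\lmul r^{h-j/2-C\delta}$.
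\end{theorem}

We will bound the number of cells that pass near $x$. To do so, we estimate their
total volume near $x$ from above, by slicing, and the volume of each one from
below.

\subsection{Separation of cells}

\begin{lemma}\label{Lem:sep}
Let $w$ have level $n$. A ball of radius $Q_{n+1}^{-2}$ meets $\cC_{w'}$ for at
most $R_{n+1}^C$ children $w'$ of $w$.
\end{lemma}

\begin{proof}
Write $Q=Q_{n+1}$ and $R=R_{n+1}$. The ball is covered by $R^C$ balls of radius
$Q^{-2}R^{-k-2}$, and we consider one of these. Fix a point $z\in\cB$ in it. If
$\cC_{w'}$ meets this ball, then $|F_{w'}^{-1}z|\le2C_1/(QR)$, because
$\|F_{w'}\|\lmul QR^k$.

Let $w'$ and $w''$ be two such children. We mark their data by one and two
primes. Lemma~\ref{Lem:mass} applies to $y'=QF_{w'}^{-1}z$ and to
$y''=QF_{w''}^{-1}z$, and we have $N'y'=N''y''$.

Fix $a>j$ and let $f=(W_a')^{-1}W_a''\in\Mod(Z_a)$. For $\zeta\in\ML(Z_a)$,
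\eqref{Eq:twist} gives
\[
\I(N'y',W_a'\zeta)=m\,\phi_a(y')\I(c_a,\zeta)+O(|\zeta|),
\]
and the same holds with two primes. Since $W_a''\zeta=W_a'f\zeta$, it follows that
$m\,\phi_a(y')\I(c_a,f\zeta)\lmul m|\zeta|+|f\zeta|$. Therefore
\[
\I(c_a,f\zeta)\lmul R^k|\zeta|+R^{-k-1}|f\zeta| .
\]
On the other hand, by Proposition~\ref{Prop:family}(2) and (3),
\[
|f\zeta|\lmul\I(c_a,f\zeta)+L_a^{-1}\I(W_a'f\zeta,c_a)
\lmul\I(c_a,f\zeta)+|\zeta| .
\]
Together these give $\|f\|\lmul R^k$. By Theorem~\ref{Thm:ES}, there are at most
$R^C$ possibilities for $W''_a$ once $w'$ is fixed.

Now suppose that $W_a'=W_a''$ for all $a>j$. Then
$\psi y''=\prod_{a\le j}T_{c_a}^{m_a'-m_a''}\psi y'$. Intersect both sides with
$d_a$, which crosses only $c_a$, and use \eqref{Eq:twist}. We get
$|m_a'-m_a''|\,\phi_a(y')\lmul1$, so $|m_a'-m_a''|\lmul R^k$. The lemma follows.
\end{proof}

\subsection{Slicing by planes}
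The linear forms $\langle\cdot,\hat c_a\rangle$ are independent. Fix a
$k$--dimensional subspace on which they are coordinates. A \emph{plane} is a
translate of this subspace.

\begin{lemma}\label{Lem:plane}
Let $w$ have level $n$ and let $\Pi$ be a plane. Then $\cC_w\cap\Pi$ has diameter
$O(Q_n^{-2})$. The plane $\Pi$ meets $\cC_{w'}$ for at most
$\Lambda_{n+1}^{2k-j}R_{n+1}^C$ children $w'$ of $w$.
\end{lemma}

\begin{proof}
Let $b_a=c_a$ for $a\le j$. For $a>j$ let $b_a$ be a fixed curve in $Z_a$ that
crosses $c_a$. Put $\sigma_a=F_wb_a$. By \eqref{Eq:type}, we have
$|\sigma_a|\gmul Q_n$ and $\hat\sigma_a=\hat c_a+O(1/R_0)$. So $\sigma_a$ lies in
$P(\tau)$, and the forms $\langle\cdot,\hat\sigma_a\rangle$ are uniformly
bi-Lipschitz coordinates on $\Pi$. For $z\in\cC_w$, \eqref{Eq:form} and
\eqref{Eq:cell} give
\[
|\langle z,\hat\sigma_a\rangle|\lmul\frac{\I(F_w^{-1}z,b_a)}{|\sigma_a|}
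\lmul Q_n^{-2}.
\]
This is the first statement.

If $z\in\cC_{w'}$ and $a\le j$, we can do better. The twists and the map $W$ in
the definition of $N$ fix $c_a$. Hence
\[
\I(F_w^{-1}z,c_a)=\I(NF_{w'}^{-1}z,c_a)=\phi_a(F_{w'}^{-1}z)\lmul Q_{n+1}^{-1}.
\]
So the cells of all the children meet $\Pi$ inside a single box, with $j$ sides
of length $O(Q_n^{-2}\Lambda_{n+1}^{-1})$ and $k-j$ sides of length
$O(Q_n^{-2})$. This box is covered by $O(\Lambda_{n+1}^{2k-j})$ balls of radius
$Q_{n+1}^{-2}$. Now apply Lemma~\ref{Lem:sep}.
\end{proof}

\subsection{The volume of a cell}

\begin{lemma}\label{Lem:vol}
There is a constant $C_2$ such that the following holds for all small $r$. Let $w$
be a node of level $n\ge1$ on a branch $\omega$. Suppose that $R_n^{-K/2}\le r$
and that $x$ is within $r$ of $\Delta_\omega$. Then
\[
\vol\big(\cC_w\cap B(x,C_2r)\big)\gmul r^k\,(Q_nR_n^k)^{-h}.
\]
\end{lemma}

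\begin{proof}
Let $A=F_w\{y\in\cY\mid|y|\le\ep/\|F_w\|\}$, where $\ep$ is a small constant. The
Thurston measure is invariant, so $\vol(A)\gmul(Q_nR_n^k)^{-h}$. Let $\Sigma$ be
the span of the $\nu_a(\omega)$. Since $A$ is bounded, its projection along
$\Sigma$ has $(h-k)$--dimensional volume $\gmul\vol(A)$.

By Lemma~\ref{Lem:flat}, the points of $A$ and the $\nu_a$ are within $O(r)$ of
the span of the $\gamma_a(w)$. The $\nu_a$ are uniformly independent, so $A$ is
within $O(r)$ of $\Sigma$. Thus each $u\in A$ can be written as
$\sum t_a\nu_a+O(r)$, with $|t_a|\le1/4$ if $\ep$ is small. Also
$x=\sum s_a\nu_a+O(r)$ with $s\in[1,2]^k$. The points
\[
u+\sum_as_a'\nu_a,\qquad|s_a'-(s_a-t_a)|\le r,
\]
lie in $B(x,C_2r)$, and hence in $\cB$. They satisfy \eqref{Eq:cell}, because
$0<s'_a\le3$. So they lie in $\cC_w$. They form a subset of $u+\Sigma$ of
$k$--dimensional volume $\gmul r^k$. The lemma follows from Fubini's theorem.
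\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:frostman}]
Let $l$ be the largest integer with $Q_l^{-2}\ge r$. Let $n$ be the smallest
integer with $R_n^{-K/2}\le r$. Since $K\eta<1$, we have $l\le n$. Recall that
$Q_{l+1}=\Lambda_1Q_l^{1+\delta}$ and $K=\delta^{-2}$. So for small $r$,
\begin{equation}\label{Eq:scales}
Q_l^{-2}\le r^{1-2\delta}\qquad\text{and}\qquad
Q_n^\eta\le R_n^{(1+\delta)/\delta}\le r^{-2(1+\delta)^2/(K\delta)}
\le r^{-8\delta}.
\end{equation}

Let $B=B(x,C_2r)$ and let $\Pi$ be a plane. We count the nodes of level $n$ whose
cell meets $B\cap\Pi$. The cells are nested, so we can count level by level. We
use Lemma~\ref{Lem:sep} up to level $l$, and Lemma~\ref{Lem:plane} after that.
The number of these nodes is at most $Q_n^{C\eta}(Q_n/Q_l)^{2k-j}$. Each of their
cells meets $\Pi$ in a set of $k$--dimensional volume $O(Q_n^{-2k})$. The planes
that meet $B$ form a set of measure $O(r^{h-k})$. Integrating over them,
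\begin{equation}\label{Eq:total}
\sum_{w\text{ of level }n}\vol(\cC_w\cap B)\lmul
r^{h-k}\,Q_n^{-j+C\eta}\,Q_l^{-(2k-j)} .
\end{equation}

Let $M$ be the number of nodes of level $n$ that lie on a branch $\omega$ for
which $\Delta_\omega$ meets $B(x,r)$. By Lemma~\ref{Lem:vol} and
\eqref{Eq:total},
\[
r^kM\lmul r^{h-k}\,Q_n^{h-j+C\eta}\,Q_l^{-(2k-j)} .
\]
By Lemma~\ref{Lem:tree}(e), the random branch passes through a given node of
level $n$ with probability at most $Q_n^{-(h-j)+C\eta}$. Given $\omega$, the point
$\sum s_a\nu_a$ lies in $B(x,r)$ with probability $O(r^k)$. Therefore, using
\eqref{Eq:scales},
\[
\mu(B(x,r))\lmul r^kM\,Q_n^{-(h-j)+C\eta}
\lmul r^{h-k}\,Q_n^{C\eta}\,Q_l^{-(2k-j)}\le r^{h-j/2-C\delta}.\qedhere
\]
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{Thm:NUE} and \ref{Thm:main}]
The set $\cE_1$ has full measure \cite{Masur82,Veech}. Let $k\ge2$ and
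$j=\lfloor k/2\rfloor$. By Proposition~\ref{Prop:exact}, the measure $\mu$ gives
full mass to the cone over $\cE_k$. By Theorem~\ref{Thm:frostman} and the mass
distribution principle, this cone has Hausdorff dimension at least
$h-j/2-C\delta$. Here $C$ depends only on $S$, and $\delta$ is arbitrary. By
Proposition~\ref{Prop:upper}, the cone has packing dimension at most $h-j/2$. This
proves Theorem~\ref{Thm:main}. Theorem~\ref{Thm:NUE} follows by taking the union
over $k\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:div}]
The upper bound is Proposition~\ref{Prop:upper}. For the lower bound take $k=2j$.
A point of $\Delta_\omega$ is filling, and it dominates the $k$ independent
measures $\nu_a$. So it lies in $\cD_j(X)$, by Proposition~\ref{Prop:short}. Now
apply Theorem~\ref{Thm:frostman} as above.
\end{proof}

\end{document}
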